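\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\mathfrak e}
\newcommand{\w}{\mathfrak w}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\R}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\Om}{\Omega}
\newcommand{\Up}{\Upsilon}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\js}{\langle s\rangle}
\newcommand{\sh}{\operatorname{sh}_k}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

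\begin{document}

\title{\textbf{Horizonless solutions and unbounded visible curvature\\ near extremal Reissner--Nordstr\"om black holes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fate of every small spherically symmetric perturbation of an extremal Reissner--Nordstr\"om black hole in the Einstein--Maxwell--charged scalar field system, for couplings $0<|\e|M<\sqrt3/4$. The solution either settles down to a subextremal or an extremal black hole, or it has no horizon at all. We then show that extremality produces an instability which can be seen from infinity. For generic small scalar data, the invariant $\Ric_{ab}\Ric^{ab}$ of the horizonless solutions becomes arbitrarily large as they approach the black hole threshold, and it does so in the causal past of null infinity. We identify the rate of growth up to an arbitrarily small loss. The proof rests on a pointwise estimate for charged waves which is uniform in the motion of the throat, and on a cross-ratio identity which controls the metric in the region that would otherwise be the black hole interior.
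\end{abstract}

\tableofcontents

\section{Introduction}

Linear waves on an extremal black hole can decay in the exterior while their transversal derivatives grow on the horizon. Fang, Giorgi and Wan \cite{FGW26} recently established this picture for slowly rotating extremal Kerr--Newman spacetimes, where superradiance is present and redshift is not. Such results are steps toward a nonlinear problem, discussed in \cite{DHRT21,Daf25}: what happens to a solution of the Einstein equations which starts near an extremal black hole? Two questions stand out. A perturbation may leave the parameters superextremal, and one wants to know what the solution then does. One also wants to know whether the instabilities of extremal horizons remain hidden, or whether they can produce strong curvature that a distant observer sees.

We answer both questions in the simplest self-gravitating model with a degenerate horizon and superradiance. This is the spherically symmetric Einstein--Maxwell system coupled to a massless scalar field $\phi$ of charge $\e$. The product $\e M$ plays the part that rotation plays in \cite{FGW26}. Set
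\[
h=\tfrac12+\sqrt{\tfrac14-\e^2M^2}.
\]

\begin{theorem}[Main results, informal version of Theorems \ref{thm:main} and \ref{thm:curv}]
Let $0<|\e|M<\sqrt3/4$. Consider characteristic data close to those of extremal Reissner--Nordstr\"om of mass $M$, with an ingoing cone that extends slightly beyond $r=M$.
\begin{enumerate}
\item The solution converges to a subextremal Reissner--Nordstr\"om black hole, or converges to an extremal one, or is \emph{horizonless}: all of its outgoing cones reach infinity. The first and third cases are open conditions, and the second separates them.
\item Let $T_e$ be the time at which the last outgoing cone leaves the throat of a horizonless solution. Then $T_e\to\infty$ at the black hole threshold. For generic small scalar data, the supremum of $\Ric_{ab}\Ric^{ab}$ over the throat grows like $T_e^{4(1-h)}$, up to a small loss in the exponent.
\end{enumerate}
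In particular, arbitrarily small smooth perturbations, with scalar field supported in a fixed compact set, create arbitrarily large curvature at points visible from null infinity.
\end{theorem}

\begin{remark}[Scope]
Each of these solutions is smooth, so the theorem does not contradict weak cosmic censorship. It shows that censorship cannot hold near extremality in the form of a uniform curvature bound. We make no claim for $|\e|M\ge\sqrt3/4$ or outside spherical symmetry. We also do not prove that the threshold is a regular hypersurface, or that a line of data crosses it only once.
\end{remark}

There are three difficulties.
\begin{enumerate}
\item The charge generates slowly decaying tails at both ends of the exterior, so there is little room in the linear estimates.
\item A horizonless solution stays near extremality for an arbitrarily long time, and afterwards the field grows again.
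\item The past of null infinity then contains the would-be interior, where the area radius is not a small perturbation of any Reissner--Nordstr\"om profile on the relevant scale.
\end{enumerate}

\subsection{Previous results}

The horizon instability is due to Aretakis \cite{Are15}. Its stronger form in the presence of superradiance was proved on extremal Kerr, under an integrability assumption, in \cite{Gaj23}. For charged fields on a fixed Reissner--Nordstr\"om background, tails and instabilities were predicted in \cite{HP98,Zim17} and proved for all couplings by Gajic \cite{Gaj26a,Gaj26b}. The weakly charged Maxwell--scalar system on a fixed background was treated in \cite{VdM22}.

For a \emph{neutral} self-gravitating field, subextremal black holes were treated in \cite{DR05,LO19}. Angelopoulos, Kehle and Unger proved codimension-one stability of the extremal solution \cite{AKU24}, and then described a whole neighborhood of it, including the regularity of the threshold \cite{AKU26}. This confirmed the numerics of \cite{MRT13}; see also \cite{KU24} for extremal black holes as critical solutions, and \cite{GL19} for their interiors. The paper \cite{AKU26} is the closest rigorous work to ours. Its bibliography lists a stability theorem for weakly charged perturbations, which we have not seen.

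For a charged self-gravitating field, Gelles and Pretorius \cite{GP26} constructed threshold solutions numerically and found apparently unbounded scalar curvature just inside their horizons. The suggestion that nearby horizonless solutions expose large curvature is theirs. Theorem \ref{thm:curv} proves it in our range of couplings. That slightly superextremal backgrounds give large collision energies was observed for particles and shells in \cite{PJKN12}.

\subsection{Sketch of the proof}

\subsubsection{A linear estimate for a moving throat}
Near the throat the quotient metric is close to that of $AdS_2$, with conformal coordinates $U,V$. The rest of the spacetime is attached along a curve, whose motion we record by the \emph{clock} $Z=dU/d\tau$. This point of view is borrowed from two-dimensional gravity \cite{MSY16}. The clock decays exponentially for a subextremal black hole and like $\tau^{-2}$ for an extremal one. For a horizonless solution it bounces. We prove one weighted $L^\infty$ estimate covering all three cases. At each end it follows from a conserved Abel transform, and the two ends are joined by compactness.

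\subsubsection{Through the bounce}
Before the bounce we compare with Reissner--Nordstr\"om by solving a Riccati equation. Afterwards this comparison fails, because outgoing radiation focuses the ingoing cones. The conformal factor is nevertheless controlled by a cross-ratio identity, whose error involves only the variation of the two-dimensional curvature. The Raychaudhuri equation then determines the clock. The ingoing radiation produces the error $\int Z^{2p-2}dV$, where $p<h$ and $Z\simeq V^2+T_e^{-2}$. This is bounded uniformly in $T_e$ when $p>3/4$, which is the reason for our range of couplings.

\subsubsection{Curvature}
The Coulomb tail from infinity enters the throat at time $T\simeq T_e$ with amplitude $T^{-2h}$. There it meets outgoing radiation of fixed size, and the relative boost is $Z^{-1}\simeq T^2$. The main work is a lower bound for this tail in the nonlinear spacetime.

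\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:pre} sets up the equations, the data and the gauge.
\item Section \ref{sec:main} defines the norms and states the results.
\item Section \ref{sec:lin} proves the linear estimate, using a mode stability lemma from Appendix \ref{sec:mode}.
\item Section \ref{sec:geo} controls the geometry.
\item Section \ref{sec:proof} completes the proofs.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{The equations in spherical symmetry}

With $D=\nabla+i\e A$ and $F=dA$, the system is
\[
\Ric_{ab}=2F_{ac}F_b{}^c-\tfrac12g_{ab}F_{cd}F^{cd}+2\re(D_a\phi\overline{D_b\phi}),\qquad
\nabla^bF_{ab}=\e\im(\phi\overline{D_a\phi}),\qquad D^aD_a\phi=0 .
\]
Write $g=-\Om^2du\,dv+r^2g_{\mathbb S^2}$, $F=\frac{Q\Om^2}{2r^2}du\wedge dv$, $\psi=r\phi$, $\lambda=\pa_vr$, $\nu=\pa_ur$. Define $\Up,\kappa,\gamma,\varpi,\sigma,\varkappa$ by
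\[
\Om^2=-4\kappa\nu=-4\gamma\lambda,\qquad
\Up=-\frac{4\lambda\nu}{\Om^2}=1-\frac{2\varpi}r+\frac{Q^2}{r^2},\qquad
\sigma=\varpi-Q,\qquad \varkappa=\frac{\varpi}{r^2}-\frac{Q^2}{r^3}.
\]
Thus $\lambda=\kappa\Up$, $\nu=\gamma\Up$ and $\Up=(1-Q/r)^2-2\sigma/r$. The equations reduce to (cf.\ \cite{Kom13})
\begin{gather}
\pa_u\lambda=\pa_v\nu=-\tfrac12\Om^2\varkappa,\label{eq:r}\\
\pa_u\kappa^{-1}=4r\Om^{-2}|D_u\phi|^2,\qquad \pa_v\gamma^{-1}=4r\Om^{-2}|D_v\phi|^2,\label{eq:ray}\\
\pa_uQ=-\e\im(\psi\overline{D_u\psi}),\qquad \pa_vQ=\e\im(\psi\overline{D_v\psi}),\label{eq:Q}\\
\pa_u\sigma=\frac{r^2}{2\gamma}|D_u\phi|^2-\Big(1-\frac Qr\Big)\pa_uQ,\qquad
\pa_v\sigma=\frac{r^2}{2\kappa}|D_v\phi|^2-\Big(1-\frac Qr\Big)\pa_vQ,\label{eq:sig}\\
\pa_u\pa_v\log\Om^2=-\tfrac12\Om^2\mathcal K,\qquad
\mathcal K=\frac{3Q^2}{r^4}-\frac{2\varpi}{r^3}+\frac4{\Om^2}\re(D_u\phi\overline{D_v\phi}),\label{eq:K}\\
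D_vD_u\psi=-(\V+i\E)\psi,\qquad [D_u,D_v]=2i\E,\label{eq:wave}
\end{gather}
where $\E=\e Q\Om^2/(4r^2)$ and $\V=\Om^2\varkappa/(2r)$. Exchanging $u$ and $v$ in \eqref{eq:wave} changes the sign of $\E$. Since $\Ric_{uu}=2|D_u\phi|^2$ and $\Ric_{vv}=2|D_v\phi|^2$, and the other components contribute squares,
\begin{equation}\label{eq:Ric}
32\,\Om^{-4}|D_u\phi|^2|D_v\phi|^2\le\Ric_{ab}\Ric^{ab}\les\Om^{-4}|D_u\phi|^2|D_v\phi|^2+Q^4r^{-8}.
\end{equation}

\subsection{Initial data and gauge}

We pose data on an ingoing cone $\{1-\de\le r\le3\}$ and an outgoing cone $\{r\ge3\}$, meeting at a sphere where $r=3$, $Q=1$ and $\varpi=1+\sigma_0$. The normalization $Q=1$ is a choice of units and of sign. Take a gauge in which $A$ pulls back to zero on both cones. The remaining free datum is a continuous function $\psi_0:[1-\de,\infty)\to\mathbb C$, smooth on each side of $r=3$, which gives the values of $\psi$. Put
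\[
\ep=\|\psi_0\|:=|\psi_0(3)|+\sup r^2|\psi_0'(r)|.
\]
The choice $(\sigma_0,\psi_0)=(0,0)$ gives extremal Reissner--Nordstr\"om. We call the outgoing cone from $r=1-\de$ the \emph{innermost cone}.

We use local well-posedness and Cauchy stability for the characteristic problem, and Kommemi's generalized extension principle \cite{Kom13}. It states the following: if a compact double null rectangle, with its future vertex removed, lies in the maximal development and has finite volume, and if $r$ and $1/r$ are bounded on it, then the vertex lies in the development too.

As in \cite{LO19,AKU24}, we anchor the gauge on a timelike curve. Let $\Gamma$ be the curve $\{r=3\}$ through the initial sphere, parametrized by $\tau\ge1$ so that its tangent has squared length $-\Up$. Choose $u=v=\tau$ on $\Gamma$. Then
\[
\kappa=-\gamma=\tfrac12\quad\text{on }\Gamma .
\]
The past of $\Gamma(T)$ is $\R_T=[1,T]^2$. We write $s=u-v$, $\js=1+|s|$ and $\tau=\min(u,v)$, so that $s\ge0$ is the side $r\le3$.

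Our bootstrap assumptions will always bound $r$, $1/r$, $\Om^2$ and, on $\Gamma$, $1/\Up$. By the extension principle, they can therefore be continued beyond $\R_T$ once they are improved, unless $\{u=T\}$ is the innermost cone.

\subsection{Reissner--Nordstr\"om backgrounds}

Let $\bar M\ge\bar Q$ be close to $1$, and let $\bar\Up(r)=1-2\bar M/r+\bar Q^2/r^2$ have roots $r_\pm$. In our gauge the corresponding solution is $\bar r(s)$, where $\bar r'=-\bar\Up(\bar r)/2$ and $\bar r(0)=3$, with $\bar\Om^2=\bar\Up(\bar r)$. Bars denote its quantities. Put
\[
k=\frac{r_+-r_-}{4r_+^2},\qquad \sh(x)=\frac{\sinh kx}{k},
\]
with $\sh(x)=x$ if $k=0$. Note that $\bar\sigma\simeq k^2$. The function $\tilde s=2r_+^2\int_r^\infty\frac{dr}{(r-r_+)(r-r_-)}$ satisfies
\[
\bar\Up\,\sh(\tilde s)^2=4r_+^4/r^2,\qquad r-\bar M=2r_+^2k\coth k\tilde s .
\]
For $s\ge0$, partial fractions give $s=\tilde s+O(1+|\log(\bar r-r_-)|)$. Hence, uniformly in $k$,
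\begin{equation}\label{eq:bg}
\bar r-\bar M\simeq k+\js^{-1},\qquad \bar\Up\simeq\sh(\js)^{-2},\qquad
\bar\Up=\frac{4r_+^2}{\sh(s)^2}\big(1+O((k+s^{-1})^{1/2})\big),
\end{equation}
the last formula for $s\ge1$. It follows that
\begin{equation}\label{eq:ker}
\bar\Up(\bar r(s))/\bar\Up(\bar r(s'))\les\langle s'\rangle^2\js^{-2}e^{-k(s-s')},\qquad 0\le s'\le s .
\end{equation}
For $s\le0$ we have $\bar r=|s|/2+O(\log(2+|s|))$. In the extremal case, therefore, $s^2\bar\E=\e\bar Q+O(|s|^{-1/2})$ and $s^2\bar\V=O(|s|^{-1})$ at both ends.

\section{Main theorem}\label{sec:main}

From now on $0<|\e|<\sqrt3/4$ and
\[
h(q)=\tfrac12+\sqrt{\tfrac14-q^2},\qquad h=h(\e),\qquad \tfrac34<p<h,\qquad \eta=4p-3 .
\]
Since $p<1$, we have $0<\eta<2p-1$.

\subsection{Clocks and weighted norms}

A \emph{clock} is a positive continuous function $Z$ on $[1,T]$. We denote a primitive of $Z$ by $U$. For $s\ge0$ define
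\[
z=U(u)-U(v)+Z(v),\qquad \ell=\frac z{Z(v)},\qquad \w=\frac{Z(u)Z(v)}{z^2}=\frac{\pa_u\ell}{\ell^2},\qquad D_*=D_u .
\]
For $s\le0$ use the same definitions with $u,v$ exchanged and with the clock $\tau^{-2}$. There $\ell\simeq\min(\js,u)$ and $\w\simeq\js^{-2}$. Set $b=(Z(\tau)+\tau^{-2})^p$ and
\[
\|\psi\|_T=\sup_{\R_T}\frac1b\Big(\frac{|\psi|}{\ell^p}+\frac{|D_*\psi|}{\ell^{p+1}\w}\Big).
\]
We will repeatedly use the following inequalities for $s\ge0$, and their mirror images for $s\le0$:
\begin{equation}\label{eq:int}
\int_v^u\ell^a\w\,du'\les\ell^{a-1}\quad(a>1),\qquad \int_u^T\ell^p\w\,du'\les\ell^{p-1}.
\end{equation}
A clock is \emph{$(K,\de_0)$-admissible} if
\begin{itemize}
\item $K^{-1}\le Z(1)\le K$ and $\int Z\le K$;
\item $b/Z^p$ and $\tau^{2p}b$ are nondecreasing up to a factor $K$;
\item $\tau^2Z(\tau)\le K\tau'^2Z(\tau')$ whenever $|\tau-\tau'|\le\de_0^{-1}$.
\end{itemize}
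In that case, on $\{|s|\le\de_0^{-1}\}$ and with constants depending only on $K$,
\begin{equation}\label{eq:loc}
\w\simeq\js^{-2},\qquad \ell\simeq\min(\js,\tau),\qquad b(u)/b(v)\simeq(v/u)^{2p}.
\end{equation}

\subsection{Statement of the main theorem}

\begin{theorem}[Main theorem]\label{thm:main}
For every sufficiently small $\de>0$ there is $\ep_0>0$ with the following property. For all data with $|\sigma_0|\le\de$ and $\ep\le\ep_0$, exactly one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] The development contains a black hole with a regular, future complete event horizon, and future null infinity is complete. The exterior is $[1,\infty)^2$. There are constants $\bar M>\bar Q$ such that, throughout the exterior,
\[
|r\phi|\les\ep\tau^{-p},\qquad
|\varpi-\bar M|+|Q-\bar Q|+|r/\bar r-1|+|\Om^2/\bar\Om^2-1|\les\ep^2\tau^{-\eta/2}.
\]
\item[\textup{(ii)}] The same holds with $\bar M=\bar Q$.
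\item[\textup{(iii)}] The innermost cone meets $\Gamma$ at a finite time $T_e$, and $r\to\infty$ along every outgoing cone. On $\R_{T_e}$ we have $|r\phi|\les\ep$ and $|\sigma-\sigma_0|+|Q-1|\les\ep^2$.
\end{enumerate}
The constants are uniform in the data. Cases \textup{(i)} and \textup{(iii)} are relatively open, for locally smooth convergence of the data. They contain the data with $\sigma_0>C\ep^2$ and $\sigma_0<-C\ep^2$ respectively. Finally, $T_e\to\infty$ along any sequence of data of type \textup{(iii)} which converges to data of type \textup{(ii)}.
\end{theorem}

\subsection{Application: curvature visible from infinity}

\begin{theorem}\label{thm:curv}
Assume that $h-p$ is sufficiently small. There are complex linear functionals $\mathfrak J_0$ and $\mathfrak K_0$ of the scalar data, each nonzero on some compactly supported function, with the following property. Suppose that $\|\hat\psi\|=1$ and $\mathfrak J_0(\hat\psi)\mathfrak K_0(\hat\psi)\ne0$. Then there are $c,\ep_1,T_*>0$ such that every solution of type \textup{(iii)} with $\psi_0=\ep\hat\psi$, $0<\ep\le\ep_1$ and $T_e\ge T_*$ satisfies
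\[
c\,\ep^4\,T_e^{\,4-4h-C\ep^2}\le\sup_{\{r\le3\}}\Ric_{ab}\Ric^{ab}\le C\big(1+\ep^4\,T_e^{\,4-4p}\big).
\]
\end{theorem}

\begin{corollary}
There is a sequence of smooth data converging smoothly to the extremal Reissner--Nordstr\"om data, with scalar fields supported in a fixed compact set, along which the supremum of $\Ric_{ab}\Ric^{ab}$ over the causal past of future null infinity tends to infinity.
\end{corollary}

\begin{proof}
Choose a compactly supported $\hat\psi$ outside the two kernels. By Theorem \ref{thm:main} and connectedness, for each small $\ep$ the set of $\sigma_0$ of type (iii) has a boundary point, which is of type (ii) and has size $O(\ep^2)$. Take $\sigma_0$ of type (iii) close enough to this point, apply Theorem \ref{thm:curv}, and let $\ep\to0$.
\end{proof}

\section{The weighted linear estimate}\label{sec:lin}

In this section $\E,\V$ are arbitrary smooth real functions on $\R_T$, and $D$ is a unitary connection satisfying the commutation relation in \eqref{eq:wave}. Bars refer to $\bar M=\bar Q=1$.

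\begin{proposition}\label{prop:lin}
There is $\de_*>0$, depending only on $\e$ and $p$, with the following property. Given $K$, $R_0\ge0$ and $R_1\ge2R_0+1$, there are $\de_0$ and $C$, independent of $T$, for which the following holds. Suppose that $Z$ is $(K,\de_0)$-admissible and
\begin{alignat}{2}
|\E-\bar\E|+|\V-\bar\V|&\le\de_0\js^{-2}&\qquad&\text{for }s\le\de_0^{-1},\label{eq:L1}\\
|\E-\e\,\mathfrak m|+|\V|&\le\de_*\mathfrak m&&\text{for }s\ge R_1,\qquad
\mathfrak m:=\frac{Z(u)Z(v+R_0)}{(U(u)-U(v+R_0))^2}.\label{eq:L2}
\end{alignat}
Then every solution of \eqref{eq:wave} satisfies
\[
\|\psi\|_T+\sup_{\R_T}\frac{|D_u\psi|+|D_v\psi|}b\le C\mathfrak d,\qquad
\mathfrak d:=|\psi(1,1)|+\sup_u\frac{|D_u\psi(u,1)|}{Z(u)}+\sup_vv^2|D_v\psi(1,v)| .
\]
\end{proposition}

\subsection{The model at the two ends}

Let $0<|q|<\frac12$, $c=h(q)+iq$ and $1-h(q)<p<h(q)$. In this subsection we write $h$ for $h(q)$. On a region $\{V_0\le V\le V_1,\ V<U\le U_1\}$, with $V_0=-\infty$ allowed, put $\zeta=U-V$ and consider
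\begin{equation}\label{eq:model}
\pa_V\pa_U\psi-\frac{2iq}\zeta\pa_U\psi+\frac{iq}{\zeta^2}\psi=F .
\end{equation}
We assume that $\psi$, $\pa_U\psi$ and $\pa_V\pa_U\psi$ are continuous, and that $\psi$ vanishes near the diagonal. For $V<y\le U_1$ define
\[
I(y,V)=\int_V^ym_y\,\pa_U\psi\,dU,\qquad m_y=\zeta^c(y-U)^{-c}(y-V)^{-\bar c}.
\]
Let $n=-\bar c\,\zeta^{c-1}(y-U)^{1-c}(y-V)^{-\bar c-1}$. Using $\bar c(1-c)=-iq$, one checks that
\[
\pa_Vm_y+2iq\zeta^{-1}m_y=n,\qquad \pa_Un=-iq\zeta^{-2}m_y .
\]
Hence $\pa_V(m_y\pa_U\psi)=\pa_U(n\psi)+m_yF$. As $n$ vanishes at $U=y$, we get $\pa_VI=\int_V^ym_yF\,dU$. In particular, for $a>1-h$,
\begin{equation}\label{eq:dI}
|F(\cdot,V)|\le f\zeta^{a-2}\quad\Longrightarrow\quad|\pa_VI(y,V)|\les f\,(y-V)^{a-h-1}.
\end{equation}
Abel's inversion formula recovers $\psi$ from $I$ without differentiation. For fixed $V$,
\begin{equation}\label{eq:abel}
\Phi(U):=\int_V^U\zeta^c\pa_U\psi\,dU'=\frac{\sin\pi c}\pi\int_V^U(U-y)^{c-1}(y-V)^{\bar c}I(y,V)\,dy,\qquad
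\psi=\frac\Phi{\zeta^c}+c\int_V^U\frac{\Phi\,dU'}{\zeta^{c+1}} .
\end{equation}
The linear map $I\mapsto\psi$ given by \eqref{eq:abel} sends $O((y-V)^{a-h})$ to $O(\zeta^a)$ for every $a>0$. It sends the constant $1$ to $C_q\zeta^{\bar c}$, where $C_q=\Gamma(\bar c)/(\Gamma(1-c)\Gamma(2h))\neq0$.

\begin{lemma}\label{lem:end}
There is $\de_*>0$ with the following property. Suppose that $\psi$ is supported in a set $\{U\ge U_0(V)\}$, with $U_0(V)>V$ continuous, and that on this set
\[
D_VD_U\psi=-(\V+i\E)\psi+F,\qquad [D_U,D_V]=2i\E,\qquad |\E-q\zeta^{-2}|+|\V|\le\de_*\zeta^{-2}.
\]
If $N:=\sup(\zeta^{-p}|\psi|+\zeta^{1-p}|D_U\psi|)$ is finite, then
\[
N\les\sup\zeta^{2-p}|F|+\sup_{V=V_0}\zeta^{1-p}|D_U\psi| .
\]
The last term is omitted if $V_0=-\infty$.
\end{lemma}

\begin{proof}
Denote the right-hand side by $f$, and consider first a solution of \eqref{eq:model}. We have $|I(y,V_0)|\les f(y-V_0)^{p-h}$ if $V_0$ is finite, and $I(y,V)\to0$ as $V\to-\infty$ otherwise. Since $p<h$, \eqref{eq:dI} gives $|I|\les f(y-V)^{p-h}$, and \eqref{eq:abel} gives $|\psi|\les f\zeta^p$. Integrating
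\[
\pa_V(\zeta^{2iq}\pa_U\psi)=\zeta^{2iq}(F-iq\zeta^{-2}\psi)
\]
from $V_0$ gives $|\pa_U\psi|\les f\zeta^{p-1}$.

In general, choose the gauge $D_U=\pa_U$, $D_V=\pa_V+ia$ with $a=-2q/\zeta$ on $U=U_1$. From $\pa_Ua=2\E$ we get $a=-2q/\zeta+O(\de_*/\zeta)$. So $\psi$ solves \eqref{eq:model} with source $F+O(\de_*N\zeta^{p-2})$, and the extra term can be absorbed.
\end{proof}

We take $\de_*$ valid for $q=\pm\e$.

\subsection{Reduction to a bounded region}

Let $[\psi]_R=\sup_{|s|\le R}|\psi|/b$. We claim that there is $R'$ such that, for all small $\de_0$,
\begin{equation}\label{eq:red}
\|\psi\|_T\les\mathfrak d+[\psi]_{2R'} .
\end{equation}
Fix $R\ge R_1$ so large that $|s^2\bar\E-\e|+|s^2\bar\V|\le\de_*/2$ for $|s|\ge R$. Let $\chi(s)$ vanish for $s\le R$ and equal $1$ for $s\ge R+1$. Apply Lemma \ref{lem:end} to $\chi(s)\psi$ in the coordinates $(U(u),U(v+R_0))$. There $\zeta\simeq z$, and the weights in $\|\cdot\|_T$ are those of $N$ multiplied by $b/Z^p$. This factor is almost nondecreasing in $V$, so we may apply the lemma separately for each $V_1$.

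In the same way, apply the lemma with $q=-\e$ to $\chi(-s)\psi$, in the coordinates $(-1/v,-1/u)$. These satisfy $dU\,dV/\zeta^2=du\,dv/s^2$, and the additional factor is now $\tau^{2p}b$. The sources are commutators with $\chi$, so we obtain
\[
\|\psi\|_T\les\mathfrak d+\sup_{|s|\le R+1}b^{-1}\big(|\psi|+|D_u\psi|+|D_v\psi|\big).
\]
To bound $D_u\psi$ at a point with $|s|\le R+1$, integrate \eqref{eq:wave} toward the past along $u=\mathrm{const}$. Stop at $s=R'$ if $u\ge2R'$, and at $v=1$ otherwise. By \eqref{eq:loc},
\[
b^{-1}|D_u\psi|\le CR'^{\,p-1}\|\psi\|_T+C_{R'}\big(\mathfrak d+[\psi]_{2R'}\big),
\]
with $C$ independent of $R'$. The same holds for $D_v\psi$. Taking $R'$ large proves \eqref{eq:red}.

\subsection{Ancient solutions}

Consider \eqref{eq:wave} on exact extremal Reissner--Nordstr\"om, in the static gauge and on the quadrant $\{u,v\le0\}$. Let $\A$ be the Banach space of locally Lipschitz solutions for which
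\[
\|\psi\|_\A=\sup\big(\js^{-p}|\psi|+\js^{1-p}|D_*\psi|\big)
\]
is finite. Integrating \eqref{eq:wave} from $-\infty$ shows that $D_u\psi$ and $D_v\psi$ are continuous. Integrating it from $s=0$ shows that they are bounded by $C\|\psi\|_\A$. So bounded sequences in $\A$ have subsequences converging locally uniformly to elements of $\A$. The proof of \eqref{eq:red}, using the null coordinates themselves and $V_0=-\infty$, gives
\begin{equation}\label{eq:redA}
\|\psi\|_\A\les\sup_{|s|\le2R'}|\psi| .
\end{equation}

\begin{lemma}\label{lem:liou}
$\A=\{0\}$.
\end{lemma}

\begin{proof}
Suppose not. The shift $\mathcal T\psi(u,v)=\psi(u-1,v-1)$ is a contraction of $\A$. A boundary point $\mu$ of its spectrum is an approximate eigenvalue, so there are unit vectors $\psi_n$ with $(\mathcal T-\mu)\psi_n\to0$. By \eqref{eq:redA}, $|\psi_n|\ges1$ at some point with $|s|\le2R'$. After applying a power of $\mathcal T$, we may assume that these points lie in a fixed compact set. A limit gives $\psi\neq0$ in $\A$ with $\mathcal T\psi=\mu\psi$.

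If $\mu=0$, then $\psi=0$ for $u,v\le-1$. For $-1\le u\le0$ the function $m(u)=\sup_{v\le-1}|\psi(u,v)|$ is bounded. Integrating \eqref{eq:wave} from $v=-\infty$ gives $|D_u\psi|\les m(u)$, so $m=0$ by Gr\"onwall's inequality. The other strip is treated in the same way, and $\psi$ then vanishes on the remaining square by uniqueness. This is a contradiction.

So $\mu=e^{i\omega_0}$ with $\im\omega_0\ge0$. With $t=(u+v)/2$, the function $e^{i\omega_0t}\psi$ is periodic in $t$. One of its Fourier coefficients is nonzero. Averaging backward translates of $\psi$ therefore produces a nonzero element $e^{-i\omega t}\chi(s)$ of $\A$ with $\im\omega\ge0$. This contradicts Lemma \ref{lem:mode}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

By \eqref{eq:wave} and \eqref{eq:int}, integration from $\Gamma$ gives $|D_u\psi|+|D_v\psi|\les b\|\psi\|_T$. It thus suffices to bound $\|\psi\|_T$. If this fails, there is a sequence of problems with $\de_0\to0$, $\|\psi_n\|_{T_n}=1$ and $\mathfrak d_n\to0$. By \eqref{eq:red} there are points $(u_n,v_n)$ with $|s|\le2R'$ at which $|\psi_n|\ges b$. The numbers $t_n=\max(u_n,v_n)$ tend to infinity, since on a bounded rectangle Gr\"onwall's inequality gives $|\psi_n|\les\mathfrak d_n$.

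Translate $(t_n,t_n)$ to the origin and divide $\psi_n$ by $b(t_n)$. Choose the gauge with $D_u=\pa_u$ everywhere and $D_v=\pa_v$ on $u=0$. By \eqref{eq:L1}, the connections and potentials converge locally uniformly on $\{u,v\le0\}$ to those of the background. By \eqref{eq:loc}, a subsequence of the functions converges locally uniformly to a nonzero solution, which after a change of gauge belongs to $\A$. This contradicts Lemma \ref{lem:liou}.\qed

\section{Estimates for the geometry}\label{sec:geo}

The constants are chosen in the order
\[
\de_*,\quad\theta,\quad K_1,\ K_2,\ K_3,\quad R_0,\quad\de_0,\quad\de,\quad\ep_0\le\de .
\]
Each is small, or large, depending on those before it. Constants multiplying a power of $\ep$ may depend on everything before $\de$.

\subsection{The far and bounded regions}

For a background $(\bar M,\bar Q)$ within $O(\de)$ of $(1,1)$, put
\[
\Delta_{\bar M,\bar Q}=|2\gamma+1|+|\varpi-\bar M|+|Q-\bar Q|+|r/\bar r-1|+|\lambda/\bar\lambda-1| .
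\]
Both bootstrap arguments below include the assumption
\begin{equation}\label{eq:O}
\Delta_{1,1}\le\de^{1/2}\qquad\text{on }\R_T\cap\{s\le\de_0^{-1}\}.
\end{equation}
It implies \eqref{eq:L1}, and also $v^2|D_v\psi(1,v)|\les\ep$. On $v=1$, \eqref{eq:ray} and the data give $\kappa=\frac12+O(\ep^2)$. So $\mathfrak d\les\ep$ for any clock comparable to $\Om^2(u,1)$.

\begin{lemma}\label{lem:far}
Assume \eqref{eq:O} and the conclusion of Proposition \ref{prop:lin} with $\mathfrak d\les\ep$. Assume also that $b\ell^{2p}\les1$ for $s\le0$. Let $e(\tau)$ be a nonincreasing upper bound for $\ep^2b+|\varpi-\bar M|+|Q-\bar Q|$ on $\Gamma$. Then $\Delta_{\bar M,\bar Q}\les e(\tau)$ for $s\le\de_0^{-1}$, with a constant depending on $\de_0$.
\end{lemma}

\begin{proof}
For $s\le0$ we have $r\simeq\js$ and $|D_v\phi|\les\ep b\ell^p\js^{-2}$. By \eqref{eq:ray}--\eqref{eq:sig}, the $v$-derivatives of $\gamma^{-1}$, $Q$ and $\sigma$ are $O(\ep^2b^2\ell^{2p+1}\w)$. By \eqref{eq:int}, these quantities differ from their values on $\Gamma$ by $O(\ep^2b^2\ell^{2p})=O(\ep^2b)$.

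Let $r_*(r)=\int_3^rdr/\bar\Up(r)$. Then $\pa_ur_*(r)=\gamma\Up/\bar\Up(r)=-\frac12+O(e)$, and integration from $\Gamma$ gives $r/\bar r=1+O(e)$. Finally, $\pa_u\log(\lambda/\bar\lambda)=2\gamma\varkappa+\bar\varkappa=O(e\js^{-2})$, which is integrable. For $0\le s\le\de_0^{-1}$ the same integrations apply, over intervals of bounded length.
\end{proof}

On $\Gamma$, equations \eqref{eq:Q} and \eqref{eq:sig} give
\begin{equation}\label{eq:Gam}
|dQ/d\tau|+|d\sigma/d\tau|\les\ep^2b^2 .
\end{equation}
For our clocks $\int b^2d\tau\les1$. So Lemma \ref{lem:far} applies with $(\bar M,\bar Q)=(1,1)$ and $e=C\de$, and it improves \eqref{eq:O}.

\subsection{Before the bounce}

Let $T_1\in(1,\infty]$ be the first time at which $\sigma=-\theta\tau^{-2}$ on $\Gamma$. For finite $T\le T_1$, take the background
\[
\bar Q=Q(T,T),\qquad \bar M=\max(\varpi,Q)(T,T),
\]
and the clock $Z=\sh^{-2}$. Both depend continuously on $T$. This clock is admissible, with $K$ absolute, when $k$ is small. It has $b\simeq\tau^{-2p}$, and for $R_0=0$ it has $\mathfrak m=\sh(s)^{-2}$. For $s\ge0$ put $m=\js^{-1}+v^{-1}$. Then $\ell=1+(k\coth ks+k\coth kv)^{-1}$, so
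\[
\ell^{-1}\simeq k+m,\qquad \w\simeq\bar\Up(\bar r).
\]

\begin{proposition}\label{prop:A}
For finite $T\le T_1$, the rectangle $\R_T$ lies in the development and $\|\psi\|_T\les\ep$. For $s\ge0$,
\begin{gather*}
|Q-\bar Q|\les\ep^2v^{-2p},\qquad
|\sigma-\bar\sigma|\les\ep^2v^{-2-\eta}+\theta T^{-2},\qquad
|2\kappa-1|\les\ep^2v^{-4p}\ell^{2p+1}\les\ep^2v^{-\eta},\\
|r-\bar r|\les\ep^2v^{-\eta}m+\theta T^{-1},\qquad
|\nu/\bar\nu-1|\les\ep^2v^{-\eta/2}+\theta\js T^{-1}.
\end{gather*}
For $s\le0$ we have $\Delta_{\bar M,\bar Q}\les\ep^2u^{-2p}+\theta T^{-2}$. The constants do not depend on $\theta$.
\end{proposition}

\begin{proof}
Assume \eqref{eq:O} and, for $s\ge0$,
\[
|\nu/\bar\nu-1|+|2\kappa-1|+|Q-\bar Q|+v^2|\sigma-\bar\sigma|\le\theta^{1/2},\qquad
|r-\bar r|\le\ep v^{-\eta}m+\theta^{3/4}T^{-1}.
\]
These hold at $T=1$. By \eqref{eq:bg} they imply \eqref{eq:L2} with $R_0=0$, for a fixed large $R_1$ and small $\theta$. Proposition \ref{prop:lin} gives $\|\psi\|_T\les\ep$. By \eqref{eq:Gam} and $4p=3+\eta$, on $\Gamma$ we have
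\[
|Q-\bar Q|\les\ep^2\tau^{-2-\eta},\qquad |\sigma-\bar\sigma|\les\ep^2\tau^{-2-\eta}+\theta T^{-2}.
\]
Lemma \ref{lem:far} improves \eqref{eq:O} and gives the bound for $s\le0$.

\emph{Ingoing transport.} For $s\ge0$ we have $|D_u\phi|\les\ep v^{-2p}\ell^{p+1}\w$. Integrating \eqref{eq:ray} and \eqref{eq:Q} from $\Gamma$, with \eqref{eq:int} and $\ell\les v$, gives the bounds for $\kappa$ and $Q$. It follows that $|1-Q/r|+|\varkappa|\les\ell^{-1}$ and $|\Up|\les\ell^{-2}$. Since $\gamma^{-1}=\Up/\nu$, \eqref{eq:sig} gives $|\pa_u\sigma|\les\ep^2v^{-4p}\ell^{2p}\w$. Its integral is $O(\ep^2v^{-1-2p})$, and $1+2p>2+\eta$.

\emph{The radius.} Let $d=r-\bar r$, which vanishes on $\Gamma$. Expanding $\pa_vr=\kappa\Up$ gives $\pa_vd=\frac12\bar\Up'(\bar r)d+E$, where
\begin{align*}
|E|&\les|2\kappa-1|\big(\js^{-2}+\ell^{-1}|d|\big)+d^2+\ell^{-1}|Q-\bar Q|+|\sigma-\bar\sigma|\\
&\les\ep^2v^{-\eta}m(k+m)+\theta T^{-2}.
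\end{align*}
The homogeneous solution is $\bar\Up(\bar r)$. Integrating backward from $\Gamma$ and using \eqref{eq:ker}, with $s'=u-v'$,
\[
|d|\les\int_v^u\frac{\langle s'\rangle^2}{\js^2}e^{-k(v'-v)}|E(u,v')|\,dv'\les\ep^2v^{-\eta}m+\theta T^{-1}.
\]
Here the terms containing $k$ are estimated by $\int ke^{-k(v'-v)}dv'\le1$.

\emph{The derivative $\nu$.} By \eqref{eq:r},
\[
|\pa_v\log(\nu/\bar\nu)|=|2\kappa\varkappa-\bar\varkappa|\les\ep^2v^{-4p}\ell^{2p}+|d|+|Q-\bar Q|+|\sigma-\bar\sigma|\les\ep^2v^{-\eta}m+\theta T^{-1}.
\]
On $\Gamma$ we have $\nu/\bar\nu=\Up/\bar\Up$. Moreover $\int_v^uv'^{-\eta}m\,dv'\les v^{-\eta}+u^{-\eta}\log(2+u)\les v^{-\eta/2}$. This proves the bound for $\nu$.

All assumptions are now improved. Also, by \eqref{eq:bg} and for $\theta$ small,
\begin{equation}\label{eq:depth}
r(T,1)\ge1-C\ep^2>1-\de ,
\end{equation}
so the innermost cone is not reached.
\end{proof}

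\subsection{Through the bounce}

Suppose that $T_1<\infty$. From now on constants may depend on $\theta$. We use the clock
\[
Z(u)=\Om^2(u,1),\qquad U(T_1)=0 .
\]
Thus $U$ is an affine parameter on the initial ingoing cone, along which $\pa_Ur=-\frac12+O(\ep^2)$. We write $V=U(v)$, and $U_e$ for the value of $U$ on the innermost cone. Proposition \ref{prop:A} with $T=T_1$, for which $k=0$, gives for $\tau\le T_1$
\begin{equation}\label{eq:Zearly}
Z(\tau)\simeq\tau^{-2}\simeq U^2+T_1^{-2},\qquad Z(\tau)=4\tau^{-2}\big(1+O(\theta+\tau^{-1/2})\big),
\end{equation}
with constants independent of $\theta$. Since $\theta T_1^{-2}\les\de$, it gives, together with \eqref{eq:depth},
\begin{equation}\label{eq:Ue}
T_1^{-1}\les\de^{1/2},\qquad \de\les U_e\les\de^{1/2}.
\end{equation}

\begin{proposition}\label{prop:B}
The innermost cone meets $\Gamma$ at a time $T_e\simeq T_1$. On $\R_{T_e}$ we have $Z\simeq U^2+T_1^{-2}$, $b\simeq Z^p$ and $|\sigma-\sigma_0|+|Q-1|\les\ep^2$, and the conclusion of Proposition \ref{prop:lin} holds with $\mathfrak d\les\ep$. For $s\ge0$,
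\[
\Om^2\simeq\w,\qquad 0<\lambda\les Z(v)/z,\qquad |\nu|\les Z(u)\big(Z(v)z^{-2}+\ep^2\big).
\]
\end{proposition}

\begin{proof}
Let $R_1=R_0^2$. On $\R_T$ assume \eqref{eq:O}, \eqref{eq:L2} and
\begin{gather}
K_1^{-1}\le Z/(U^2+T_1^{-2})\le K_1,\label{eq:B1}\\
K_2^{-1}\le\Om^2/\w\le K_2,\qquad |\nu|\le K_3Z(u)/z,\qquad |\lambda|\le K_3Z(v)/z\qquad(s\ge0).\label{eq:B2}
\end{gather}
These hold at $T=1$. In Steps 1 and 2, constants which do not multiply a power of $\ep$ depend only on $\theta,K_1,K_2$.

By \eqref{eq:B1}, for $s\ge0$ we have $z\les1$ and
\begin{equation}\label{eq:ZZ}
Z(u)\les Z(v)+z^2,\qquad Z(v)\les Z(u)+z^2 .
\end{equation}
For $\tau\ge T_1$, the function $U^2+T_1^{-2}$ is increasing, and its logarithmic $\tau$-derivative is $O(\de^{1/2})$. Together with \eqref{eq:Zearly}, this shows that $Z$ is admissible, with $K$ depending only on $K_1$, and that $b\simeq Z^p$. For $u\ge T_1$ we have
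\begin{equation}\label{eq:time}
T-u=\int dU/Z\les Z(u)^{-1/2}.
\end{equation}
So $b\ell^{2p}\les1$ for $s\le0$. Also $\int b^2d\tau\simeq\int Z^{2p-1}dU\les1$. Proposition \ref{prop:lin} and Lemma \ref{lem:far} therefore apply. They improve \eqref{eq:O} and give, for $s\ge0$,
\begin{equation}\label{eq:field}
|\psi|\les\ep z^p,\qquad |D_u\psi|+|D_u\phi|\les\ep Z(u)z^{p-1},\qquad |D_v\psi|+|D_v\phi|\les\ep Z(v)^p .
\end{equation}
Here $1-\de\le r\le3$, because $\nu<0<\lambda$ on this side of $\Gamma$ by \eqref{eq:ray}.

\emph{Step 1: first-order quantities.} Let
\[
\Lambda=-Z(u)/\gamma=4\lambda Z(u)/\Om^2=\Up Z(u)/|\nu| ,
\]
which equals $2Z(u)$ on $\Gamma$. Integrate \eqref{eq:ray} from $\Gamma$, using \eqref{eq:field}. Since $4p-4>-1$,
\begin{equation}\label{eq:Lam}
0\le\Lambda-2Z(u)\les\ep^2z^2\int_V^UZ^{2p-2}dV'\les\ep^2z^2,\qquad
0\le\kappa^{-1}-2\les\ep^2\frac{z^{2p+1}}{Z(v)} .
\end{equation}
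Put $X=Z(v)/z+z$, so that $Z(v)+z^2\les X^2\les1$. From \eqref{eq:ZZ} and \eqref{eq:Lam},
\[
\lambda\les Z(v)/z,\qquad |\nu|\les Z(u)\big(Z(v)z^{-2}+\ep^2z^{2p-1}\big),\qquad 0<\Up\les X^2 .
\]
This improves the bounds involving $K_3$.

By \eqref{eq:Gam}, on $\Gamma$ we have $\sigma=-\theta T_1^{-2}+O(\ep^2Z)$. By \eqref{eq:Q}, $|Q-Q(v,v)|\les\ep^2z^{2p}$. Since $|1-Q/r|\les X+|\sigma|^{1/2}$, \eqref{eq:sig} gives
\[
|\pa_U\sigma|\les\ep^2\big(Z(v)+z^2\big)z^{2p-2}+\ep^2\big(X+|\sigma|^{1/2}\big)z^{2p-1}.
\]
Integrate from $\Gamma$, and use $z|\sigma|^{1/2}\le z^2+|\sigma|$ to absorb the supremum of $|\sigma|$. We find
\begin{equation}\label{eq:sigB}
\sigma=-\theta T_1^{-2}+O\big(\ep^2(Z(v)+z^2)\big),\qquad |1-Q/r|\les X .
\end{equation}
The curvature in \eqref{eq:K} therefore satisfies
\begin{equation}\label{eq:Kest}
|\mathcal K-Q(v,v)^{-2}|\les X+\ep^2z^{p+1}Z(v)^{p-1}.
\end{equation}

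\emph{Step 2: the conformal factor.} For $u_1<u_2$ define
\[
N(v)=\int_{u_1}^{u_2}\Om^2du,\qquad \mathcal C(v)=\frac{N(v)^2}{\Om^2(u_1,v)\,\Om^2(u_2,v)},\qquad \xi(u)=\frac1N\int_{u_1}^u\Om^2du' .
\]
With $f=\pa_v\log\Om^2$, integration by parts and \eqref{eq:K} give the cross-ratio identity
\[
\pa_v\log\mathcal C=2\int f\,d\xi-f(u_1)-f(u_2)=\frac12\int_{u_1}^{u_2}(2\xi-1)\,\mathcal K\,\Om^2du .
\]
Since $\int(2\xi-1)\Om^2du=0$, we may subtract from $\mathcal K$ any function of $v$.

Fix $(u,v)$ with $s\ge R_1$. Take $u_1=v+R_0$ and $u_2=u$, and integrate the identity over $[1,v]$. The interval $[U(u_1),U(u_2)]$ has length $O(1/R_0)$, by \eqref{eq:Zearly} and \eqref{eq:Ue}. The last term of \eqref{eq:Kest} contributes $\ep^2\iint z^{p-1}Z(V')^{p-1}dU'dV'\les\ep^2$. By \eqref{eq:ZZ}, the term $X$ contributes at most a multiple of
\[
\iint\Big(\frac{Z(U')}{z^3}+\frac1z\Big)dU'dV'\les\frac{Z(u_1)}{U(u_1)-U(v)}+\frac{\log R_0}{R_0}\les R_0^{-1/2}.
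\]
Hence $\mathcal C(v)=\mathcal C(1)(1+O(R_0^{-1/2}))$. By the definition of $Z$, we have $\mathcal C(1)=1/\mathfrak m(u,v)$.

It remains to evaluate $N(v)^2/\Om^2(u_1,v)$. The part of $N(v)$ with $s\ge R_1$ is $O(1/R_1)$. For $v\ge R_1$ this follows from $\w=\pa_u\ell/\ell^2$ and \eqref{eq:loc}. For $v\le R_1$ it follows from $\w\les Z(u')$ and \eqref{eq:Ue}. On the remaining part, \eqref{eq:O} applies. For the extremal background, $\int_{R_0}^\infty\bar\Om^2ds=2(\bar r(R_0)-1)$ and $\bar\Om^2=(1-1/\bar r)^2$. So $N(v)^2/\Om^2(u_1,v)=4+O(1/R_0)$, and we conclude that
\begin{equation}\label{eq:Mob}
\Om^2=4\,\mathfrak m\,\big(1+O(R_0^{-1/2})\big)\qquad(s\ge R_1).
\end{equation}

For $s\ge R_1$, monotonicity gives $1-\de\le r\le r(v+R_1,v)\le1+C/R_1$, while $\varpi$ and $Q$ are $1+O(\de)$. So \eqref{eq:Mob} improves \eqref{eq:L2} when $R_0$ is large.

Moreover $\mathfrak m\simeq\w$ there, with constants depending only on $K_1$. Indeed, if $v\ge R_0$, then $Z\simeq Z(v)$ on $[v,v+2R_0]$. If $v\le R_0$, both sides are comparable to $Z(u)$ by \eqref{eq:Zearly} and \eqref{eq:Ue}. For $0\le s\le R_1$ we have $\Om^2\simeq\js^{-2}\simeq\w$ by \eqref{eq:O} and \eqref{eq:loc}. This improves the bound involving $K_2$.

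\emph{Step 3: the clock.} For $u\le T_1$, \eqref{eq:B1} is improved by \eqref{eq:Zearly}. Let $u>T_1$, and let $L$ be a large absolute constant. Choose
\[
v=4/U\quad\text{if }U\ge4L/T_1,\qquad v=T_1/2\quad\text{otherwise}.
\]
Then $v\ges\de^{-1/2}$ and $v^{-2}\simeq U^2+T_1^{-2}$. On the segment from $(T_1,v)$ to $(u,v)$ we have $s\ge R_1$, $z\simeq1/v$ and, by \eqref{eq:Lam}, $\kappa=\frac12+O(\ep^2)$. So \eqref{eq:Mob} and \eqref{eq:Zearly} give on this segment
\[
\frac{|\nu|}{Z}=(1+o(1))\frac{8v^{-2}}{(U'-U(v+R_0))^2},\qquad
U(v+R_0)=-4\Big(\frac1v-\frac1{T_1}\Big)(1+o(1)).
\]
Here $o(1)$ is small when $\theta$ and $1/R_0$ are. In particular $\Lambda(u,v)\simeq\Up(u,v)$. The constants in this step do not depend on the $K_i$.

By Proposition \ref{prop:A}, $r(T_1,v)-Q(u,v)=O(T_1^{-1}+\ep^2v^{-1})$. By \eqref{eq:sigB}, $\sigma(u,v)=-\theta T_1^{-2}+O(\ep^2v^{-2})$. In the case $v=T_1/2$, it follows that $|r-Q|\les T_1^{-1}$ and $-\sigma\simeq T_1^{-2}$ at $(u,v)$. In the case $v=4/U$, integrating $\nu$ along the segment gives
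\[
r-Q=-v^{-1}\big(1+o(1)+O(L^{-1})\big).
\]
In both cases $\Up=(1-Q/r)^2-2\sigma/r\simeq v^{-2}$. By \eqref{eq:Lam},
\[
2Z(u)=\Lambda(u,v)+O(\ep^2v^{-2})\simeq U^2+T_1^{-2}.
\]
This improves \eqref{eq:B1} when $K_1$ is large.

The bootstrap therefore continues until $U(T)=U_e$. By \eqref{eq:time}, this happens at a time $T_e\simeq T_1$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

\paragraph{The case $T_1=\infty$.} By \eqref{eq:Gam}, $(\varpi,Q)$ converges along $\Gamma$ to some $(\bar M,\bar Q)$, and $\bar M\ge\bar Q$ by the definition of $T_1$. Letting $T\to\infty$ in Proposition \ref{prop:A} gives the stated estimates on $[1,\infty)^2$.

As $u\to\infty$, $r(u,1)$ decreases to a value $r_{\mathcal H}>1-\de$. In the regular coordinate $3-r(u,1)$, the conformal factor is
\[
\Om^2/|\nu(u,1)|\simeq\sh(u)^2/\sh(\js)^2,
\]
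which is bounded for bounded $v$. By the extension principle, the outgoing cone from $r_{\mathcal H}$ lies in the development for all $v$. On this cone $r$ is bounded and the conformal factor is $\simeq e^{2kv}$, so the cone is future complete. To its future $r$ is smaller still, by \eqref{eq:ray}. On the earlier cones $r\to\infty$. Hence this cone is the event horizon. Since $\Om^2\simeq1$ for $s\le0$, null infinity is complete. This is case (i) or (ii).

\paragraph{The case $T_1<\infty$.} By Proposition \ref{prop:B}, every outgoing cone meets $\Gamma$, and the stated bounds hold on $\R_{T_e}$. We continue outward by the argument of \cite{Daf05}. Where $\nu<0<\lambda$, the Hawking mass $\mathsf m=r(1-\Up)/2$ satisfies
\[
\pa_u\mathsf m\le0,\qquad \pa_v\mathsf m\ge\tfrac12r\Up\,\pa_v\log|\gamma|\ge0 .
\]
On the initial outgoing cone, the constraints give $\mathsf m\le1+O(\de)$. So $\Up\ge\frac14$ in $\{r\ge3\}$, and $\lambda$ remains positive. Since $\kappa$ decreases in $u$, the volume is locally finite, and the extension principle shows that every outgoing cone exists for all $v$. The second inequality shows that $|\gamma|$, and hence $|\nu|$, is bounded. Thus $r(u,v)\ge r(1,v)-Cu\to\infty$. This is case (iii).

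\paragraph{Openness.} Case (iii) is equivalent to the innermost cone reaching $r=4$, so it is open by Cauchy stability. By \eqref{eq:Gam}, on $\Gamma$,
\begin{equation}\label{eq:var}
|\sigma(\tau')-\sigma(\tau)|\le C\ep^2\tau^{-2-\eta}\qquad(\tau\le\tau'\le T_1).
\end{equation}
In case (i), choose $T$ with $\sigma(T)>C\ep_0^2T^{-2-\eta}$. This inequality and $T_1>T$ persist for nearby data, which are then of type (i) by \eqref{eq:var}. Taking $\tau=1$ in \eqref{eq:var} proves the assertions for $|\sigma_0|>C\ep^2$. Finally, the condition $T_1>T$ is open for each $T$. So $T_1\to\infty$ when the data converge to data of type (ii).\qed

\subsection{Proof of Theorem \ref{thm:curv}}

For the upper bound, \eqref{eq:field} gives
\[
\Om^{-2}|D_u\phi||D_v\phi|\les\ep^2z^{p+1}Z(v)^{p-1}\les\ep^2T_1^{2-2p},
\]
and we use \eqref{eq:Ric}.

For the lower bound, we use the background of Proposition \ref{prop:A} at time $T_1$, which is extremal. Put
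\[
q=\e\bar Q,\qquad h_q=h(q)=h+O(\ep^2),\qquad c=h_q-iq,\qquad \vartheta=h_q-p,
\]
\[
\beta=\eta/2,\qquad T=T_1/4,\qquad S=T^{\beta/8}.
\]
We take $h-p$ and $\ep$ so small that $0<\vartheta<\beta\min(\beta,1-p)/20$ and $\vartheta<1-h_q$. In this proof $o(1)$ denotes a negative power of $T$. The \emph{box} is the set $\{T\le t\le2T,\ |s|\le S\}\subset\R_{T_1}$, where $t=(u+v)/2$.

Choose the gauge $D_v=\pa_v$, $D_u=\pa_u+ia$, with $a=q/\bar r$ on $v=T_1$. Then
\[
a=q/\bar r+2\int_v^{T_1}(\E-\bar\E)\,dv'.
\]
By Proposition \ref{prop:A},
\begin{alignat}{2}
\js|a-q/\bar r|+\js^2\big(|\E-\bar\E|+|\V-\bar\V|\big)&\les u^{-2p}&\qquad&\text{for }s\le0,\label{eq:out}\\
|a-q/\bar r|+|\E-\bar\E|+|\V-\bar\V|&\les T^{-\beta}&&\text{in the box}.\label{eq:box}
\end{alignat}

\paragraph{Step 1: the tail in the far region.} In this step $U=-1/v$ and $V=-1/u$, so that $U\le y_*:=-1/T_1$. Let $\tilde\psi=\chi(-s)u^{-2iq}\psi$, where $\chi$ vanishes below $1$ and equals $1$ above $2$. On its support $\ell\simeq\zeta/V^2$. By \eqref{eq:out}, $\tilde\psi$ solves \eqref{eq:model}, with $-q$ in place of $q$, and with
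\[
|F|\les\ep\zeta^{p-2}\ell^{-\beta}\simeq\ep|V|^{2\beta}\zeta^{p-\beta-2}.
\]
Since $p-\beta>1-h_q$, \eqref{eq:dI} gives $|\pa_VI|\les\ep|V|^{2\beta}(y-V)^{-1-\vartheta-\beta}$. Hence, for $V'\le V<y\le y_*$,
\begin{equation}\label{eq:Idiff}
|I(y,V)-I(y,V')|\les\ep|V|^{2\beta}(y-V)^{-\vartheta-\beta}+\ep|V'|^{\beta-\vartheta}.
\end{equation}
Inserting $|\pa_U\tilde\psi|\les\ep\zeta^{p-1}$ into the definition of $I$ gives, for $|y|\le|V'|/2$,
\[
|I(y,V')-I(y_*,V')|\les\ep|V'|^{-\vartheta}(|y|/|V'|)^{1-h_q}.
\]
Take $V'=-T^{-1/2}$ and define $\mathfrak J=I(y_*,V')$. For $|V|\simeq1/T$ we obtain
\[
I(y,V)=\mathfrak J+O\big(\ep T^{-2\beta}(y-V)^{-\vartheta-\beta}\big)+o(1)\ep .
\]
Now apply \eqref{eq:abel} on the side $s=-S$ of the box, where $\zeta=S/(uv)$. The first error term contributes $\ep T^{-2p}S^{p-\beta}=o(1)\ep S^{h_q}T^{-2h_q}$. Therefore
\begin{equation}\label{eq:tail}
\psi=C_{-q}\,\mathfrak J\,S^{\bar c}\,t^{-2h_q}+o(1)\,\ep S^{h_q}T^{-2h_q}\qquad(s=-S).
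\end{equation}

\paragraph{Step 2: the tail enters the throat.} Let $\Psi(s)$ be the average of $\psi$ over $t$ against $T^{-1}\chi_1(t/T)$, where $\chi_1\in C_c^\infty((1,2))$ is nonnegative with integral $1$. In the box, $|\psi|+|D_u\psi|+|D_v\psi|\les\ep ST^{-2p}$. Each $t$-derivative gains a factor $T^{-1}$ after averaging. So the equation $D_uD_v\psi=(i\E-\V)\psi$ and \eqref{eq:box} give
\[
-(\pa_s+iq/\bar r)\pa_s\Psi+(\bar\V-i\bar\E)\Psi=O(\ep ST^{-2p-\beta}).
\]
Up to a phase, the homogeneous equation is the zero frequency case of \eqref{eq:ode}, after rescaling $\bar Q$ to $1$. Its solutions and their derivatives are bounded as $s\to+\infty$, where they oscillate, and are $O(|s|^{h_q})$ as $s\to-\infty$. Variation of constants yields
\[
|\Psi(-S)|\les S^{h_q}\big(|\Psi(S)|+|\Psi'(S)|\big)+\ep S^4T^{-2p-\beta}.
\]
At $s=S$, the averages of $D_v\psi$ and $D_u\psi$ are $-\Psi'$ and $\Psi'+iq\Psi/\bar r$, up to $O(\ep ST^{-2p-\beta})$. There $|q/\bar r|\simeq1$ and $|D_u\psi|\les\ep T^{-2p}S^{p-1}$. By the choice of $\vartheta$, all these errors are $o(1)\ep T^{-2h_q}$. Comparing with \eqref{eq:tail}, we find a point with $s=S$ and $v\simeq T$ at which
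\[
|D_v\psi|\ges\big(|\mathfrak J|-o(1)\ep\big)T^{-2h_q}.
\]
Transport $D_v\psi$ from this point along $v=\mathrm{const}$ to the innermost cone. By Proposition \ref{prop:B} and \eqref{eq:int}, its modulus changes by $O(\ep T^{-2p}S^{p-1})$. On the innermost cone $z\ges\de$, so $\lambda|\psi|\le C_\de\ep T^{-2}$. Thus
\begin{equation}\label{eq:low}
|D_v\phi|(T_e,v)\ges\big(|\mathfrak J|-o(1)\ep\big)T^{-2h_q}\qquad\text{for some }v\simeq T,\ v\le T_1 .
\end{equation}

\paragraph{Step 3: the two functionals.} Consider any sequence of solutions of type (iii) with $\psi_0=\ep\hat\psi$, $\ep\to0$ and $T_1\to\infty$. Such sequences exist by Theorem \ref{thm:main}, and $\sigma_0\to0$ along them by \eqref{eq:var}. By Cauchy stability, the geometry converges on compact sets to extremal Reissner--Nordstr\"om, and $\psi/\ep$ converges to the linear solution $\psi^\circ$ with data $\hat\psi$. The function $\psi^\circ$ inherits the bounds of Propositions \ref{prop:A} and \ref{prop:B}.

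By \eqref{eq:Idiff}, $\mathfrak J=I(y_*,-1/u)+O(\ep u^{\vartheta-\beta})$ for fixed $u$. Also $m_0=|s|^cu^{\bar c-c}$. Dominated convergence gives
\begin{equation}\label{eq:Jlim}
\frac{|\mathfrak J|}\ep\longrightarrow\lim_{u\to\infty}\Big|\int_u^\infty|s|^{h-i\e}\,\pa_v\big(\chi(-s)\psi^\circ\big)\,dv\Big| .
\end{equation}

To evaluate this limit, let $\Xi$ be a zero frequency solution of \eqref{eq:ode} with $D_v\Xi\to0$ as $s\to+\infty$. It carries nonzero flux, so it is not a multiple of the real solution which behaves like $|s|^{1-h}$ as $s\to-\infty$. We may thus normalize $\Xi=|s|^h+O(|s|^{1-h})$ there. Then $D_u\Xi\to0$ as $s\to-\infty$. In our present gauge, $\overline\Xi$ is $|s|^{h-i\e}+O(|s|^{1-h})$ times a phase depending only on $u$.

By \eqref{eq:wave}, the one-form $\overline\Xi D_u\psi^\circ du+\overline{D_v\Xi}\,\psi^\circ dv$ is closed. Apply Stokes' theorem to it in $\{s\ge0\}$, and to its difference with $d(\overline\Xi\psi^\circ)$ in $\{s\le0\}$. The fluxes through the horizon and null infinity vanish. Hence
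\[
\mathfrak J_0(\hat\psi):=\overline\Xi\psi^\circ(\tau,\tau)+\int_\tau^\infty\overline\Xi D_u\psi^\circ(u,\tau)\,du+\int_\tau^\infty\overline\Xi D_v\psi^\circ(\tau,v)\,dv
\]
does not depend on $\tau$. As $\tau\to\infty$, the first two terms are $O(\tau^{-p})$. The modulus of the third differs from the expression in \eqref{eq:Jlim} by $O(\tau^{1-h-p})$. So $|\mathfrak J|/\ep\to|\mathfrak J_0(\hat\psi)|$. Taking $\tau=1$ shows that $\mathfrak J_0$ is nonzero on $C_c^\infty((3,\infty))$, because $\Xi$ is not constant on the initial outgoing cone. Functionals of this type appear in the linear asymptotics of \cite{Gaj26b}.

Next let $D_U=Z(u)^{-1}D_u$, with the clock of Proposition \ref{prop:B}. On the innermost cone and for $v\le T_1$, we have
\[
|D_vD_U\psi|\les\ep Z(v)z^{p-2}\le C_\de\ep v^{-2}.
\]
So, in a gauge parallel along that cone, $D_U\psi^\circ$ has a limit $\mathfrak K_0(\hat\psi)$ as $v\to\infty$. Along our sequence, $|D_U\psi|/\ep\to|\mathfrak K_0(\hat\psi)|$ at the point in \eqref{eq:low}. The same holds for $r|D_U\phi|/\ep$, since $|\pa_Ur|\le C_\de T^{-2}+C\ep^2$ there.

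To see that $\mathfrak K_0\ne0$, take $\hat\psi$ supported in $[1-\de,1-\de+a]$, with $|\hat\psi'|\le1=\hat\psi'(1-\de)$. Then $\psi^\circ$ is supported in a strip of width $O(a)$ in $U$. On this strip $\int(|\E|+|\V|)Z(u)^{-1}dv\le C_\de$. By Gr\"onwall's inequality, $|D_U\psi^\circ|$ changes by at most $C_\de a$ along the innermost cone, so its limit is nonzero for small $a$.

\paragraph{Conclusion.} The sequence in Step 3 was arbitrary. So for $\ep$ small and $T_e$ large, at the point in \eqref{eq:low},
\[
|D_v\phi|\ges\ep|\mathfrak J_0(\hat\psi)|T^{-2h_q},\qquad
|D_u\phi|\ges\ep|\mathfrak K_0(\hat\psi)|Z(u),\qquad
\Om^2\les Z(u)\,T^{-2}\de^{-2}.
\]
By \eqref{eq:Ric}, $\Ric_{ab}\Ric^{ab}\ge c\,\ep^4T^{4-4h_q}$ at this point. Since $T\simeq T_e$ and $h_q=h+O(\ep^2)$, the proof is complete.\qed

\appendix
\section{Mode stability}\label{sec:mode}

Mode stability for the charged field on extremal Reissner--Nordstr\"om is proved in \cite{Gaj26a}. We give a direct argument for our range of couplings, which includes the two threshold frequencies.

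Let $\bar M=\bar Q=1$, $q=\e$ and $\rho=-s/2$. In the static gauge $D_t=\pa_t+iq/r$, and $\psi=e^{-i\omega t}\chi$ solves \eqref{eq:wave} if and only if
\begin{equation}\label{eq:ode}
\pa_\rho^2\chi+\big((\omega-q/r)^2-\Up\Up'/r\big)\chi=0 .
\end{equation}

\begin{lemma}\label{lem:mode}
If $\im\omega\ge0$ and $e^{-i\omega t}\chi\in\A$, then $\chi=0$.
\end{lemma}

\begin{proof}
By complex conjugation we may assume $q>0$. Put $x=r-1=e^y$ and $w=x^{1/2}\chi/r$. With primes denoting $\pa_y$,
\[
w''+(f^2-\tfrac14)w=0,\qquad f=f_1+if_2=\omega x+2\omega-q+(\omega-q)/x .
\]
Note that $f_2=(x+2+1/x)\im\omega\ge|f_2'|$. Suppose that $w\not\equiv0$. We use the standard asymptotics at the singular points $x=0,\infty$ \cite{Olv74}.

If $\omega\neq0$, the bound on $D_v\psi$ along $v=0$ excludes the incoming solution. So $w'/w=if-\frac12+o(1)$ as $y\to\infty$. If $\omega=0$, the solutions behave like $\rho^h$ and $\rho^{1-h}$, and the bound $\chi=O(\rho^p)$ forces $w,w'\to0$. Similarly, as $y\to-\infty$, we have $w'/w=-if+\frac12+o(1)$ if $\omega\ne q$, and $w,w'\to0$ if $\omega=q$.

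\emph{The case $\re\omega\notin(0,q)$.} Here $f_1$ has a strict sign, and $J=\im(\bar ww')$ satisfies $J'=-2f_1f_2|w|^2$. If $\im\omega>0$, then $J\to0$ at both ends, which is impossible. If $\omega$ is real, then $J$ is constant. Its limits at $\pm\infty$ are those of $\pm f|w|^2$, or zero at a threshold. They have weakly opposite signs and are not both zero, which is again impossible.

\emph{The case $0<\re\omega<q$.} Now $f_1$ has a unique zero $y_*$. The function $f_1'-f_1$ is monotone, equals $q$ at $y_*$, and tends to $q-2\re\omega$. So $|f_1'-f_1|\le q$ for $y\ge y_*$. Put
\[
X=w'-if_1w,\qquad \bar wX=\alpha_1+i\alpha_2,\qquad G=1+2f_2,\qquad H=\tfrac14+f_2^2,\qquad \mathcal Q=|X|^2+G\alpha_1 .
\]
For large $y$ we have $X=-(G/2+o(1))w$, so $\mathcal Q<0$. Differentiation gives
\[
\mathcal Q'=2(H+f_2')\alpha_1+2(f_1-f_1')\alpha_2+G\big(|X|^2+H|w|^2\big).
\]
At a zero of $\mathcal Q$ with $X=0$, this is positive. At a zero with $X\ne0$, substitute $\alpha_1=-|X|^2/G$ and $|w|^2|X|^2=\alpha_1^2+\alpha_2^2$ to get
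\[
\mathcal Q'=\frac{G^2-H-2f_2'}G\,|X|^2+2(f_1-f_1')\alpha_2+\frac{GH}{|X|^2}\,\alpha_2^2 .
\]
For $y\ge y_*$ this is positive, because
\[
(G^2-H-2f_2')H\ge\tfrac34\cdot\tfrac14>q^2\ge(f_1-f_1')^2 .
\]
Hence $\mathcal Q$ has no zero on $[y_*,\infty)$. In particular $\re(\bar ww')=\alpha_1<0$ at $y_*$.

The reflection $y\mapsto-y$ preserves the form of the problem, replacing $(\omega,q)$ by $(\omega-q,-q)$. The same argument then gives $\re(\bar ww')>0$ at $y_*$. This is a contradiction.
\end{proof}

\begin{thebibliography}{PJKN12}
\small
\bibitem[AKU24]{AKU24} Y. Angelopoulos, C. Kehle, R. Unger. \emph{Nonlinear stability of extremal Reissner--Nordstr\"om black holes in spherical symmetry}. arXiv:2410.16234.
\bibitem[AKU26]{AKU26} Y. Angelopoulos, C. Kehle, R. Unger. \emph{The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold}. arXiv:2603.10378.
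\bibitem[Are15]{Are15} S. Aretakis. \emph{Horizon instability of extremal black holes}. Adv. Theor. Math. Phys. \textbf{19} (2015).
\bibitem[Daf05]{Daf05} M. Dafermos. \emph{Spherically symmetric spacetimes with a trapped surface}. Class. Quantum Grav. \textbf{22} (2005).
\bibitem[Daf25]{Daf25} M. Dafermos. \emph{The stability problem for extremal black holes}. Gen. Relativ. Gravit. \textbf{57} (2025), 60.
\bibitem[DHRT21]{DHRT21} M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor. \emph{The non-linear stability of the Schwarzschild family of black holes}. arXiv:2104.08222.
\bibitem[DR05]{DR05} M. Dafermos, I. Rodnianski. \emph{A proof of Price's law for the collapse of a self-gravitating scalar field}. Invent. Math. \textbf{162} (2005).
\bibitem[FGW26]{FGW26} A. J. Fang, E. Giorgi, J. Wan. \emph{Wave decay and horizon instability on strongly charged extremal Kerr--Newman black holes}. arXiv:2606.29956.
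\bibitem[Gaj23]{Gaj23} D. Gajic. \emph{Azimuthal instabilities on extremal Kerr}. arXiv:2302.06636.
\bibitem[Gaj26a]{Gaj26a} D. Gajic. \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes I: integrated energy estimates}. arXiv:2603.28874.
\bibitem[Gaj26b]{Gaj26b} D. Gajic. \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes II: late-time tails and instabilities}. arXiv:2603.28861.
\bibitem[GL19]{GL19} D. Gajic, J. Luk. \emph{The interior of dynamical extremal black holes in spherical symmetry}. Pure Appl. Anal. \textbf{1} (2019).
\bibitem[GP26]{GP26} Z. Gelles, F. Pretorius. \emph{A nonlinear endpoint of charged horizon instabilities}. arXiv:2602.11256.
\bibitem[HP98]{HP98} S. Hod, T. Piran. \emph{Late-time evolution of charged gravitational collapse and decay of charged scalar hair. II}. Phys. Rev. D \textbf{58} (1998).
\bibitem[Kom13]{Kom13} J. Kommemi. \emph{The global structure of spherically symmetric charged scalar field spacetimes}. Comm. Math. Phys. \textbf{323} (2013).
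\bibitem[KU24]{KU24} C. Kehle, R. Unger. \emph{Extremal black hole formation as a critical phenomenon}. arXiv:2402.10190.
\bibitem[LO19]{LO19} J. Luk, S.-J. Oh. \emph{Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data II}. Ann. PDE \textbf{5} (2019).
\bibitem[MRT13]{MRT13} K. Murata, H. S. Reall, N. Tanahashi. \emph{What happens at the horizon(s) of an extreme black hole?} Class. Quantum Grav. \textbf{30} (2013).
\bibitem[MSY16]{MSY16} J. Maldacena, D. Stanford, Z. Yang. \emph{Conformal symmetry and its breaking in two-dimensional nearly anti-de Sitter space}. Prog. Theor. Exp. Phys. (2016).
\bibitem[Olv74]{Olv74} F. W. J. Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.
\bibitem[PJKN12]{PJKN12} M. Patil, P. S. Joshi, M. Kimura, K. Nakao. \emph{Acceleration of particles and shells by Reissner--Nordstr\"om naked singularities}. Phys. Rev. D \textbf{86} (2012).
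\bibitem[VdM22]{VdM22} M. Van de Moortel. \emph{Decay of weakly charged solutions for the spherically symmetric Maxwell-charged-scalar-field equations on a Reissner--Nordstr\"om exterior space-time}. Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).
\bibitem[Zim17]{Zim17} P. Zimmerman. \emph{Horizon instability of extremal Reissner--Nordstr\"om black holes to charged perturbations}. Phys. Rev. D \textbf{95} (2017).
\end{thebibliography}

\end{document}
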